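# Kazhdan's mass formula for reductive groups and for symplectic local systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Kazhdan proved that the formal degree of a supercuspidal representation of $GL_n(\mathbb F_q((t)))$ is the sum of the formal degrees at $\infty$ of its globalizations on $\mathbb G_m$ that are tame at $\infty$. He asked whether the Galois form of this identity holds for other groups. We prove the automorphic form for every split reductive group, in every characteristic. We also prove a mass formula for $Sp_{2n}$-valued local systems. It shows that Kazhdan's question has a negative answer for $SO_{2n+1}$, $n\ge2$, and it gives the correction.

## 1. Introduction

Let $k=\mathbb F_q$ have characteristic $p$, let $E=k(t)$, and let $\mathbb A$ be the adeles of $E$. Let $\mathcal W$ be the Weil group of the maximal extension of $E$ unramified outside $\{0,\infty\}$ and tame at $\infty$. Fix $\ell\neq p$ and $\overline{\mathbb Q}_\ell\cong\mathbb C$. An $\ell$-adic representation $\rho$ of $\mathcal W$ has local Langlands parameters $\rho_0$ and $\rho_\infty$.

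### Previous results

For an $n$-dimensional discrete parameter $\varphi$, let $r(\varphi)$ be the formal degree of the corresponding representation of $GL_n$, divided by that of the Steinberg representation. Put $r(\varphi)=0$ if $\varphi$ is not discrete. Kazhdan [K2, Theorem 1.2] proved that for irreducible $\varphi$,
$$r(\varphi)=\sum_{\rho:\ \rho_0\cong\varphi} r(\rho_\infty).\tag{1}$$
He asked whether (1) holds for every split group with connected centre. There $r(\varphi)$ is defined so that the member of the $L$-packet labelled by $\tau$ has formal degree $r(\varphi)\dim\tau$. His proof uses a division algebra, which has no analogue outside type $A$.

For other groups, globalizations with controlled ramification were constructed by Gan–Lomelí [GL] and Gan–Harris–Sawin [GHS]. Exact counts are known for special local data, such as simple supercuspidal and Steinberg components (Gross [Gr], Heinloth–Ngô–Yun [HNY]). I know of no earlier form of (1) for arbitrary supercuspidal representations outside type $A$, and no earlier answer to Kazhdan's question.

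### New results

Let $G$ be split, connected and reductive. Every irreducible smooth representation $\sigma$ of $G$ over a local field has an Euler–Poincaré degree $r(\sigma)\in\mathbb Q$, recalled in §2. For a discrete series it is the formal degree divided by that of the Steinberg representation. For other tempered representations it is $0$.

**Theorem A.** *Let $G$ be any split connected reductive group over $k$, and let $\pi$ be an irreducible unitary supercuspidal representation of $G(E_0)$. Then*
$$r(\pi)=\sum_\Pi m(\Pi)\,r(\Pi_\infty).$$
*The sum is finite. It runs over the cuspidal automorphic representations $\Pi$ with $\Pi_0\cong\pi$, with $\Pi_\infty$ of depth zero, and with $\Pi_v^{G(\mathcal O_v)}\ne0$ for $v\ne0,\infty$. Here $m(\Pi)$ is the multiplicity in the cuspidal spectrum.*

For $GL_n$ this is (1), by Lafforgue's correspondence and Ramanujan theorem [La].

Now take $G=SO_{2n+1}$, with dual group $Sp_{2n}$. Write $S_\varphi$ and $S_\rho$ for centralizers in $Sp_{2n}$. For a bounded local parameter $\varphi$ put
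$$\gamma(\varphi)=|\gamma(0,\mathrm{Sym}^2\varphi,\psi)|,$$
where $\psi$ is an unramified additive character. This number is nonzero exactly when $\varphi$ is discrete. In that case put
$$r(\varphi)=\frac{2}{|S_\varphi|}\cdot\frac{\gamma(\varphi)}{\gamma(\varphi_{\rm St})},$$
and otherwise put $r(\varphi)=0$. This is Kazhdan's $r(\varphi)$ by the formula of Hiraga–Ichino–Ikeda [HII], proved for this group in [ILM] in characteristic $0$ and in [AK] in odd characteristic. We use it as the definition in every characteristic.

**Theorem B.** *Let $p$ be arbitrary. Let $\varphi:W_{E_0}\to Sp_{2n}(\overline{\mathbb Q}_\ell)$ be a sum of pairwise non-isomorphic irreducible symplectic representations. The set $A(\varphi)$ of conjugacy classes of $\rho:\mathcal W\to Sp_{2n}(\overline{\mathbb Q}_\ell)$ extending $\varphi$ is finite, and*
$$\frac{\gamma(\varphi)}{|S_\varphi|}=\sum_{\rho\in A(\varphi)}\frac{\gamma(\rho_\infty)}{|S_\rho|}.$$
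*Equivalently,*
$$r(\varphi)=\sum_{\rho\in A(\varphi),\ \rho_\infty\text{ discrete}}[S_{\rho_\infty}:S_\rho]\;r(\rho_\infty).\tag{2}$$

The hypothesis covers all discrete parameters that are trivial on $SL_2$, including the reducible ones.

**Corollary C.** *For every $q$ and every $n\geq2$, there is an irreducible parameter $\varphi$ of $SO_{2n+1}$ for which the right side of (1) is strictly smaller than the left side.*

For general $G$ our result is automorphic only, and non-tempered $\Pi_\infty$ are counted with their Euler–Poincaré degree. We do not prove (2) for other groups, or for $\varphi$ nontrivial on $SL_2$.

Both theorems come from an index theorem on the twin building of $G(k[t^{\pm1}])$, proved in §3. It needs neither a trace formula nor a construction of supercuspidal representations. It uses the Schneider–Stuhler resolution and a cancellation over faces similar to one in [BKV]. The use of a twisted orbital integral to isolate symplectic parameters goes back to Shahidi and to Chenevier–Clozel [CC]. The transfer of twisted characters between close local fields appears in [GV].

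## 2. Degrees

Let $F$ be a non-archimedean local field with residue field $k$, integers $\mathcal O$ and uniformizer $\varpi$. Let $X$ be the reduced building of $G(F)$, $A$ the apartment of a split maximal torus $T$, and $C\subset A$ the standard chamber. Let $G^\flat\subset G(F)$ be the subgroup generated by the parahoric subgroups. The stabilizer in $G^\flat$ of a facet $a$ is the parahoric $P_a$. Its pro-$p$ radical is $P_a^+$.

We treat two cases together.

* **(I)** $G$ is arbitrary, $\theta=1$, and $H=G$.
* **(II)** $G=GL_{2n}$ and $\theta(g)=J\,{}^tg^{-1}J^{-1}$, where $J$ is antidiagonal with alternating entries $\pm1$. Then $\theta$ preserves the standard pinning, and $H=G^\theta=Sp_{2n}$.

In case (II) the $\theta$-stable facets are the self-dual lattice chains. Thus, for every $p$, the map $a\mapsto a^\theta$ identifies them with the facets of the building of $H$, and $P_a\cap H(F)$ is the corresponding parahoric.

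In both cases the set $\mathcal S$ of $\theta$-stable faces of $C$ represents the $H^\flat$-orbits of $\theta$-stable facets. Give the Iwahori subgroups of $H(F)$ volume $1$. For $\theta$-stable $a$ put
$$v(a)=\operatorname{vol}(P_a\cap H(F)),\qquad \epsilon(a)=(-1)^{\dim a^\theta}.$$
These numbers depend on $F$ only through $q$.

Let $\widetilde G=G^\flat\rtimes\langle\theta\rangle$. The conjugacy class of $\theta$ is closed; in case (II) it is the set of alternating forms with unit determinant. So
$$O(h)=\int_{H^\flat\backslash\widetilde G}h(g^{-1}\theta g)\,dg$$
is a trace on the Hecke algebra of $\widetilde G$.

A finitely generated projective smooth $\widetilde G$-module is given by an idempotent matrix $(h_{ij})$ over this algebra. Its *degree* is $\sum_iO(h_{ii})$. A complex is *perfect* if it is quasi-isomorphic to a bounded complex of such modules. Alternating sums extend the degree to perfect complexes, and it is additive in exact triangles.

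Let $(M_a)$ be a $\widetilde G$-equivariant family of finite-dimensional spaces indexed by the facets, with smooth actions of the stabilizers. Then $\bigoplus M_a$ is finitely generated and projective, and
$$\deg\Big(\bigoplus_aM_a\Big)=\sum_{a\in\mathcal S}\frac{\operatorname{tr}(\theta\mid M_a)}{v(a)}.\tag{3}$$
Indeed, for $K$ compact open, the degree of $\operatorname{ind}_K^{\widetilde G}M$ is the value of $O$ on the function $1_K(g)\operatorname{tr}(g^{-1}|M)/\operatorname{vol}K$. Splitting the integral into $(H^\flat,K)$-double cosets gives (3).

Let $\pi$ be an irreducible smooth representation of $G(F)$ with a compatible action of $\langle\theta\rangle$. For an integer $e\geq0$ let $U_a^{(e)}=G(F)_{a,e+}$, so that $U_a^{(0)}=P_a^+$. If $e\ge\operatorname{depth}\pi$, the complex
$$C_i(\pi)=\bigoplus_{\dim a=i}\pi^{U_a^{(e)}}\otimes \mathrm{or}_a$$
is a resolution of $\pi$ ([SS, II.3], [MS, Theorem 2.4]). Here $\mathrm{or}_a$ is the orientation line. If $\theta a=a$, then $\theta$ acts on it by $(-1)^{\dim a}\epsilon(a)$. Hence
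$$\deg_\theta\pi=\sum_{a\in\mathcal S}\frac{\epsilon(a)}{v(a)}\operatorname{tr}\big(\theta\mid\pi^{U_a^{(e)}}\big)\qquad\text{for every integer }e\geq\operatorname{depth}\pi.\tag{4}$$
In case (I) we drop the subscript and define $r(\pi)=\deg\pi/\deg\mathrm{St}$. The following known lemma justifies this.

**Lemma 2.1** (Schneider–Stuhler, Meyer). *For tempered $\pi$, the number $\deg\pi$ is a fixed positive multiple of the formal degree if $\pi$ is a discrete series, and is $0$ otherwise.*

*Proof.* Work with the central character of $\pi$ fixed. Up to a positive constant, (4) is the value at $1$ of the Euler–Poincaré function of $\pi$ [SS, III.4]. The trace of this function on $\sigma$ is $\sum(-1)^i\dim\operatorname{Ext}^i(\pi,\sigma)$, which vanishes for all but finitely many irreducible $\sigma$. So only discrete series $\sigma$ contribute to the Plancherel formula. For these the trace is $1$ if $\sigma\cong\pi$ and $0$ otherwise, in any characteristic, by [Me]. ∎

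## 3. The index theorem

### The twin building

Put $G_v=G(E_v)$, with building $X_v$, for $v=0,\infty$. An affine root $\alpha=\dot\alpha+j$ defines a subgroup $U_\alpha=u_{\dot\alpha}(kt^j)$ of $G(k[t^{\pm1}])$. Let $\Lambda$ be generated by $T(k)$ and all the $U_\alpha$. Since $k[t^{\pm1}]$ is Euclidean, we have $G(k[t^{\pm1}])=\Lambda\, T(k[t^{\pm1}])$, and $\Lambda=G(k[t^{\pm1}])\cap G_v^\flat$ for both $v$.

Identify the two standard apartments with $A$, so that $U_\alpha$ fixes $\{\alpha\geq0\}$ in $X_0$ and $\{\alpha\le0\}$ in $X_\infty$. In this section $f$ denotes a facet of $X_0$, while $a,b$ denote facets of $X_\infty$. Put
$$\Gamma_a=\Lambda\cap P_a^+,\qquad N(f,a)=\operatorname{Stab}_{\Gamma_a}(f).$$
The group $\Gamma_a$ is discrete in $G_0$, and $N(f,a)$ is finite. Since $k[t^{\pm1}]$ is dense in $E_\infty$,
$$G_\infty^\flat=\Lambda P_a^+,\qquad G_\infty=G(k[t^{\pm1}])P_a^+.\tag{5}$$

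We use two standard facts on the twin building of $\Lambda$ [AB, Chapters 6 and 8]. Let $W$ be the affine Weyl group.

**(B1)** Every pair $(f,a)$ is $\Lambda$-conjugate to a pair in $A\times A$, unique up to $W$. Every $\Gamma_C$-orbit of facets of $X_0$ contains exactly one facet of $A$.

**(B2)** For $f,a\subset A$, the stabilizer of the pair is $\Lambda_{f,a}=N(f,a)\rtimes Q(f,a)$, where
$$N(f,a)=\prod_{\alpha(f)\ge0,\ \alpha(a)<0}U_\alpha,\qquad Q(f,a)=\langle T(k),U_\alpha:\alpha(f)\ge0,\ \alpha(a)=0\rangle .$$
The group $Q(f,a)$ is parabolic in $L_a=\langle T(k),U_\alpha:\alpha(a)=0\rangle\cong P_a/P_a^+$.

**Theorem 3.1.** *In case (I) or (II), let $\pi$ be an irreducible smooth representation of $G_0$ with a compatible action of $\langle\theta\rangle$. Suppose that all the groups $H_i(\Gamma_a,\pi)$ are finite-dimensional. Then*
$$\deg_\theta\pi=\sum_{a\in\mathcal S}\frac{\epsilon(a)}{v(a)}\sum_i(-1)^i\operatorname{tr}\big(\theta\mid H_i(\Gamma_a,\pi)\big).$$

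### Projections of facets

For $f,a\subset A$, let $a\circ f$ be the facet reached by moving a point of $a$ slightly towards $f$. This is Tits's projection. An affine root has on $a\circ f$ its sign on $a$ if that is nonzero, and its sign on $f$ otherwise. It follows from (B2) that
$$N(f,a)=N(f,a')\iff a\circ f=a'\circ f.\tag{6}$$
In particular $N(f,a)=N(f,a\circ f)$. The image of $P_{a\circ f}$ in $L_a$ is opposite to $Q(f,a)$, so
$$[L_a:Q(f,a)]=[P_a:P_{a\circ f}].\tag{7}$$

Fix $f$, a point $x\in f$, and a facet $b$ with $b\circ f=b$. Choose a chamber having $b$ as a face, and let $\Delta$ be its set of simple affine roots. Let $\Delta_0\subset\Delta$ consist of the roots vanishing on $b$; these vanish on $f$ too. Let $\Delta_+\subset\Delta$ consist of the roots positive on $f$.

The faces of $b$ are the facets $a_I$ on which exactly the simple roots in $\Delta_0\sqcup I$ vanish. Here $\Delta_0\sqcup I$ must contain no irreducible component of $\Delta$. A root vanishing on $a_I$ is an integral combination of $\Delta_0\sqcup I$ with coefficients of one sign. Hence
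$$a_I\circ f=b\iff I\subset\Delta_+ .$$
Call $\beta\in\Delta_+$ *free* if its component is not contained in $\Delta_0\cup\Delta_+$. A free root divides the fibre $\{a:a\circ f=b\}$ into pairs $\{a_I,a_{I\cup\{\beta\}}\}$.

**Lemma 3.2.** *(i) The sum $\sum_{a\circ f=b}(-1)^{\dim a}$ is $1$ if $b=f$ and $0$ otherwise.*

*(ii) Given $c>0$, all but finitely many $b$ admit a free root $\beta$ with $\beta(x)>c$.*

*Proof.* Each component of $\Delta$ satisfies a relation $\sum m_\alpha\alpha=1$ with positive integers $m_\alpha$.

(i) If $b=f$, the sum is the Euler characteristic of the closure of $f$. If $b\neq f$, some $\alpha\in\Delta$ lies outside $\Delta_0\cup\Delta_+$. By the relation, its component meets $\Delta_+$. So there is a free root, and the terms cancel in pairs.

(ii) If $\alpha(x)\ge-c'$ for all $\alpha\in\Delta$, the distance from $x$ to $b$ is bounded in terms of $c'$. So for all but finitely many $b$, some $\alpha\in\Delta$ has $\alpha(x)<-c'$. For large $c'$ the relation gives $\beta$ in the same component with $\beta(x)>c$. This $\beta$ is free. ∎

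### A functor that preserves degrees

Let $\mathcal R=C_c^\infty(G_\infty^\flat)$, and let $\mathcal R^{P_a^+}$ denote invariants under left translation. For a representation $V$ of $\Lambda\rtimes\langle\theta\rangle$, define a complex by
$$D(V)_j=\Big(V\otimes\bigoplus_{\dim a=j}\mathcal R^{P_a^+}\otimes\mathrm{or}_a\Big)_\Lambda .$$
The differential is the cellular boundary, formed with the inclusions $\mathcal R^{P_a^+}\subset\mathcal R^{P_{a'}^+}$ for faces $a'$ of $a$. Right translation and the diagonal action of $\theta$ make $D(V)$ a complex of smooth $\widetilde G_\infty$-modules.

By (5), each $\Lambda$-orbit of pairs $(a,P_a^+g)$ contains exactly one pair $(a',P_{a'}^+)$, namely the one with $a'=g^{-1}a$. Its stabilizer is $\Gamma_{a'}$. Thus, functorially in $V$,
$$D(V)_j=\bigoplus_{\dim a=j}V_{\Gamma_a}\otimes\mathrm{or}_a.\tag{8}$$
The group $\widetilde G_\infty$ permutes these summands as it permutes the facets, and $P_a^+$ acts trivially on the summand of $a$.

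**Proposition 3.3.** *Let $V=\bigoplus_fV_f$ come from an equivariant family on $X_0$ as in (3). Then $D(V)$ is perfect, and $\deg D(V)=\deg V$.*

*Proof.* By (B1),
$$D(V)=\bigoplus_{(f,a)\in W\backslash(A\times A)}\big(V_f\otimes\mathcal R^{P_a^+}\big)_{\Lambda_{f,a}}\otimes\mathrm{or}_a .$$
Let $D^m$ be the sum of the terms with $|N(f,a)|\le m$. It is a $\widetilde G_\infty$-subcomplex, because $N(f,a')\subset N(f,a)$ when $a'$ is a face of $a$. In the description (8), it replaces $V_{\Gamma_a}$ by the finite-dimensional space
$$M_a^m=\bigoplus_{f\in\Gamma_a\backslash X_0,\ |N(f,a)|\le m}(V_f)_{N(f,a)}.$$
So $D^m$ is a bounded complex of finitely generated projectives.

**Step 1: $D^m\to D(V)$ is a quasi-isomorphism for large $m$.** It suffices to show that $D^m/D^{m-1}$ is acyclic for large $m$. By (6), this quotient is a direct sum of complexes $D(f,b)$. Here $f$ is a face of $C$, $|N(f,b)|=m$, and the terms of $D(f,b)$ are indexed by $\{a:a\circ f=b\}$.

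Fix $x\in f$. By smoothness there is $c$ such that $U_\alpha$ acts trivially on $V_f$ whenever $\alpha(x)>c$. For large $m$, Lemma 3.2(ii) gives a free root $\beta$ with $\beta(x)>c$.

Consider a pair $a=a_I$, $a'=a_{I\cup\{\beta\}}$ with $\beta\notin I$. Let $R$ be generated by the $U_\alpha$ with $\alpha(a')=0$ and $\alpha(a)>0$. It is the unipotent radical of a parabolic subgroup of $L_{a'}$; let $\overline R$ be the opposite radical. Roots vanishing on $a'$ have the same sign on $f$ as on $b$. Therefore
$$Q(f,a')=R\rtimes Q(f,a),\qquad \mathcal R^{P_a^+}=\big(\mathcal R^{P_{a'}^+}\big)^{\overline R}.$$

Every root $\alpha$ of $R$ is a nonnegative integral combination of $\Delta_0\cup I\cup\{\beta\}$ in which $\beta$ occurs. Hence $\alpha(x)\geq\beta(x)>c$, and $R$ acts trivially on $V_f$. The group $N=N(f,a)=N(f,a')$ acts trivially on $\mathcal R^{P_{a'}^+}$. So the component of the differential from $a$ to $a'$ is, up to sign, the natural map
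$$\Big((V_f)_N\otimes(\mathcal R^{P_{a'}^+})^{\overline R}\Big)_{Q(f,a)}\longrightarrow\Big((V_f)_N\otimes(\mathcal R^{P_{a'}^+})_{R}\Big)_{Q(f,a)}.$$
By the theorem of Howlett–Lehrer [HL], the map $Y^{\overline R}\to Y_R$ is bijective for every complex representation $Y$ of the finite reductive group $L_{a'}$. Thus $D(f,b)$ is the cone of an isomorphism, and is acyclic.

**Step 2: the trace of $\theta$ on $M_a^m$.** A superscript $H$ denotes the objects defined above for the group $H$. For $\theta$-stable $f$ and $a$ put
$$t(f,a)=\operatorname{tr}\big(\theta\mid(V_f)_{N(f,a)}\big)\quad\text{if }|N(f,a)|\le m,$$
and $t(f,a)=0$ otherwise. This function is $\Lambda^H$-invariant. We claim that for $a\in\mathcal S$,
$$\operatorname{tr}(\theta\mid M_a^m)=\sum_{f\in\Gamma_a^H\backslash X_0^\theta}t(f,a).\tag{9}$$

Only case (II) needs proof. The quotient $\Gamma_C/\Gamma_a$ is the product of the $U_\alpha$ with $\alpha(a)=0$ and $\alpha(C)<0$. For $f\subset A$, let $U'_f$ be the product of those that also satisfy $\alpha(f)<0$. By (B1) and (B2), the facets $uf$ with $f\subset A$ and $u\in U'_f$ represent $\Gamma_a\backslash X_0$ without repetition.

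This set of representatives is $\theta$-stable. So the $\theta$-stable orbits are those with $\theta f=f$ and $\theta u=u$. For every $p$, the fixed group $(U'_f)^\theta$ is the product of the corresponding root groups of $Sp_{2n}$, that is, $(U'_f)^H$. The fixed representatives are therefore the analogous representatives for $H$. This proves (9).

**Step 3: cancellation.** Let $f\subset A$ be $\theta$-stable. By (7) for $H$, the orbit of $f$ under the stabilizer of $a$ in $\Lambda^H$ splits into $v(a)/v(a\circ f)$ orbits of $\Gamma_a^H$. Here we use that projection in $A$ restricts to projection in $A^\theta$. Also $t(f,a)=t(f,a\circ f)$ by (6). So (3), (9) and (B1) give the finite sum
$$\deg D^m=\sum_{(f,a)\in W^H\backslash(A^\theta\times A^\theta)}\epsilon(a)\,\frac{t(f,a\circ f)}{v(a\circ f)}.$$

Now choose representatives with $f\in\mathcal S$, and group the terms by $b=a\circ f$. The stabilizer of $b$ in $W^H$ fixes all faces of $b$, so no two members of a fibre are identified. By Lemma 3.2(i) for $H$, only $b=f$ contributes. Since $N(f,f)=1$, we obtain
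$$\deg D^m=\sum_{f\in\mathcal S}\frac{\operatorname{tr}(\theta\mid V_f)}{v(f)}=\deg V.\qquad∎$$

*Proof of Theorem 3.1.* Consider the double complex $D(C_i(\pi))_j$. By Proposition 3.3, its total complex is perfect of degree $\sum_i(-1)^i\deg C_i(\pi)=\deg_\theta\pi$.

The group $\Gamma_a$ acts on $X_0$ with finite stabilizers, so $C_\bullet(\pi)$ is a projective resolution over $\mathbb C[\Gamma_a]$. By (8), the homology of the double complex in the $i$-direction is
$$\bigoplus_{\dim a=j}H_i(\Gamma_a,\pi)\otimes\mathrm{or}_a.$$
By hypothesis these are families as in (3). Additivity of the degree gives the formula. ∎

## 4. Proof of Theorem A

Let $K=\prod_{v\ne0,\infty}G(\mathcal O_v)$. The Iwasawa decomposition, strong approximation for $\mathbb G_a$ and $\operatorname{Pic}k[t^{\pm1}]=0$ give $G(\mathbb A)=G(E)G_0G_\infty K$. With (5) this yields
$$G(E)\backslash G(\mathbb A)/KP_a^+=\Gamma_a\backslash G_0.\tag{10}$$

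The restriction of $\pi$ to $G_0^\flat$ has compactly supported coefficients, so it is projective. It is therefore projective over $\mathbb C[\Gamma_a]$, and $H_i(\Gamma_a,\pi)=0$ for $i>0$.

The dual of $H_0(\Gamma_a,\pi)$ is $\operatorname{Hom}_{G_0}(\pi,C^\infty(\Gamma_a\backslash G_0))$. View the functions in the image of such a map as functions on $G(E)\backslash G(\mathbb A)$. They are cuspidal, because their constant terms factor through Jacquet modules of $\pi$. By (10) for the maximal central torus, that torus acts on them by one unitary character determined by $\pi$.

Cusp forms with this character form a semisimple representation, which is finite-dimensional at each level [Ha]. Hence
$$\dim H_0(\Gamma_a,\pi)=\sum_\Pi m(\Pi)\dim\Pi_\infty^{P_a^+}<\infty,$$
with $\Pi$ as in the theorem. Substitute this in Theorem 3.1, case (I), and apply (4) with $e=0$ to each $\Pi_\infty$. We get $\deg\pi=\sum m(\Pi)\deg\Pi_\infty$. Finally, $\deg\mathrm{St}$ is the same at $0$ and at $\infty$. ∎

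## 5. Twisted degrees are gamma factors

Let $F$ be any non-archimedean local field, and let $\varphi:W_F\times SL_2(\mathbb C)\to Sp_{2n}(\mathbb C)$ be a bounded parameter. The corresponding representation $\pi_\varphi$ of $GL_{2n}(F)$ is tempered, generic and self-dual, with trivial central character.

Let $U$ be the upper unitriangular group, with the character $u\mapsto\psi(\sum u_{i,i+1})$. Let $\theta$ act on $\pi_\varphi$ so as to preserve the Whittaker functional $\lambda$. This action does not depend on $\psi$. Indeed, changing $\psi$ amounts to conjugating by a diagonal matrix that is $\theta$-fixed modulo the centre.

**Proposition 5.1.** *There is a constant $\kappa\ne0$, depending only on $F$ and $n$, such that $\deg_\theta\pi_\varphi=\kappa\,\gamma(\varphi)$ for all such $\varphi$.*

In characteristic $0$ we use three known results.

**(L1)** (Harish-Chandra; Clozel [Cl] in the twisted case.) The twisted character $\Theta_\pi$ is locally integrable. Near $0$ in $\operatorname{Lie}H$,
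$$\Theta_\pi(\exp(Z)\theta)=c(\pi)+\sum_{\mathcal N\neq0}c_{\mathcal N}(\pi)\,\hat\mu_{\mathcal N}(Z).$$
The sum is over the nonzero nilpotent orbits, and $\hat\mu_{\mathcal N}(\varpi^2Z)=q^{\dim\mathcal N}\hat\mu_{\mathcal N}(Z)$.

**(L2)** (Arthur [Ar, Theorems 1.5.1 and 2.2.1].) There is a packet $\Pi_\varphi$ of tempered representations of split $SO_{2n+1}(F)$ such that $\Theta_{\pi_\varphi}(\delta)=\sum_{\sigma\in\Pi_\varphi}\Theta_\sigma(\delta')$ when $\delta'$ is a norm of the strongly regular element $\delta$. The transfer factor is trivial here (see [Oi]); a different constant normalization would only change $\kappa$. If $\varphi$ is discrete, $\Pi_\varphi$ consists of $|S_\varphi|/2$ discrete series. Otherwise it contains no discrete series. For the inputs left open in [Ar], see [AGIKMS] and [HD].

**(L3)** (Ichino–Lapid–Mao [ILM].) For a fixed Haar measure and discrete $\varphi$, every member of $\Pi_\varphi$ has formal degree $\gamma(\varphi)/|S_\varphi|$.

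*Proof in characteristic $0$.* Put $\pi=\pi_\varphi$. The number $\operatorname{tr}(\theta\mid\pi^{U_a^{(e)}})$ is the mean of $\Theta_\pi$ over $U_a^{(e)}\theta$. We have $U_a^{(e)}=1+\varpi^e\mathfrak P_a$, with $\mathfrak P_a$ the radical of a hereditary order.

Let $Y$ lie in the $(-1)$-eigenspace of $\theta$ on $\mathfrak{gl}_{2n}$, and let $Z\in\mathfrak{sp}_{2n}$. The element $\exp(Y)\exp(Z)\exp(Y)\theta$ is conjugate to $\exp(Z)\theta$. The analytic map $(Y,Z)\mapsto\exp(Y)\exp(Z)\exp(Y)$ has the invertible differential $2Y+Z$ at $0$. So for large $e$ it identifies the lattice $\{2Y+Z\in\varpi^e\mathfrak P_a\}$ with $U_a^{(e)}$, preserving normalized measures.

The trace is therefore the mean of $\Theta_\pi(\exp(Z)\theta)$ over $\varpi^e\mathfrak l_a$, for a fixed lattice $\mathfrak l_a\subset\mathfrak{sp}_{2n}$. By (L1), for large $e=2j$ this is a polynomial in $q^j$ with constant term $c(\pi)$. The sum (4) does not depend on $e$, so
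$$\deg_\theta\pi=\chi_{H}\,c(\pi),\qquad \chi_H=\sum_{a\in\mathcal S}\epsilon(a)/v(a).\tag{11}$$
The same argument in case (I), using the exponential map, gives $\deg\sigma=\chi_G\,c(\sigma)$ for $G=SO_{2n+1}$ and for $G=Sp_{2n}$. Taking $\sigma=\mathrm{St}$ shows that both constants $\chi_G$ are nonzero.

Take $Z=\operatorname{diag}(z_1,\dots,z_n,-z_n,\dots,-z_1)$ small and regular. A norm of $\exp(Z)\theta$ is $\exp(Z')$, where $Z'=\operatorname{diag}(2z_1,\dots,2z_n,0,-2z_n,\dots,-2z_1)$. Apply (L2) to $\varpi^{2j}Z$ and compare the constant terms in $q^j$. This gives $c(\pi_\varphi)=\sum_{\sigma\in\Pi_\varphi}c(\sigma)$.

By (11), $\deg_\theta\pi_\varphi$ is thus a fixed nonzero multiple of $\sum_{\sigma\in\Pi_\varphi}\deg\sigma$. By Lemma 2.1, (L2) and (L3), this sum is a fixed nonzero multiple of $\gamma(\varphi)$.

*Proof in characteristic $p$.* Let $K_l$ be the principal congruence subgroup of level $l$. Let $F'$ be a field of characteristic $0$ sufficiently close to $F$. Kazhdan's isomorphism [K1] identifies the Hecke algebras of $GL_{2n}(F)$ and $GL_{2n}(F')$ at level $l$. It matches the elements of $GL_{2n}(\mathcal O/\varpi^l)$, and it matches the diagonal matrices whose entries are powers of the uniformizers. Hence it commutes with $\theta$.

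For large $l$ it takes $\pi=\pi_\varphi$ to $\pi'=\pi_{\varphi'}$, where $\varphi'$ corresponds to $\varphi$ under Deligne's isomorphism [Ga]. So $\varphi'$ is bounded and symplectic, and $\gamma(\varphi')=\gamma(\varphi)$ [De]. Transport the action of $\theta$ to $\pi'$. By (4), $\deg_\theta\pi'=\deg_\theta\pi$ for large $l$.

We must check that the transported action preserves the Whittaker functional $\lambda'$; compare [Le]. Take $\psi$ unramified. Let $v_0\in\pi$ be the new vector, fixed by some $K_c$ with $c\geq1$. Put $w=v_0-\theta v_0$. Since $\lambda(w)=0$, the $\psi$-average of $w$ over a large compact open subgroup of $U$ vanishes. So for some $m$, with $d=\operatorname{diag}(\varpi^{m(2n-1)},\dots,\varpi^m,1)$,
$$\int_{U(\mathcal O)}\psi\Big(\varpi^{-m}\sum u_{i,i+1}\Big)^{-1}\pi(ud)w\,du=0.$$

Choose $l\ge c+2nm$, and then choose $F'$. The vector $\pi(d)w$ is $K_l$-fixed, and so is its counterpart over $F'$. The displayed equation is thus an identity in the Hecke module, and it holds for $\pi'$ with a matching character $\psi'$. It gives $\lambda'(v_0')=\lambda'(\theta v_0')$.

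The vector $v_0'$ is the new vector of $\pi'$, so $\lambda'(v_0')\neq0$ [JPSS]. As $\lambda'\circ\theta=\pm\lambda'$, the sign is $+$.

Apply this to $\varphi$ and $\varphi_{\rm St}$ with the same $F'$. The proposition follows with $\kappa=\deg_\theta\mathrm{St}/\gamma(\varphi_{\rm St})\neq0$. ∎

## 6. Proof of Theorem B

Write $\varphi=\varphi_1\oplus\dots\oplus\varphi_\nu$ with $\varphi_i$ irreducible of dimension $n_i$. Let $\tau_i$ be the corresponding supercuspidal representations. They are distinct and self-dual, with trivial central characters. Put $\pi=\pi_\varphi=\tau_1\times\dots\times\tau_\nu$.

Let $\Xi$ be the set of unordered collections $\xi=\{\Pi_1,\dots,\Pi_s\}$ of cuspidal automorphic representations of general linear groups such that:

* each $\Pi_j$ is unramified outside $\{0,\infty\}$ and has depth zero at $\infty$;
* the cuspidal supports of the $\Pi_{j,0}$ add up to $\{\tau_1,\dots,\tau_\nu\}$.

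Then $\Pi_{j,0}=\times_{i\in I_j}\tau_i$ for a partition $(I_j)$ of $\{1,\dots,\nu\}$. In particular the $\Pi_j$ are distinct. Their central characters are trivial, by (10) for $GL_1$. The set $\Xi$ is finite by [Ha].

The induced representation $\Pi_\xi=\Pi_1\times\dots\times\Pi_s$ is irreducible and everywhere tempered [La]. Looking at the place $0$ shows that $\xi=\xi^\vee$ if and only if every $\Pi_j$ is self-dual. Write $s(\xi)=s$.

**Lemma 6.1.** *The groups $H_i(\Gamma_a,\pi)$ are finite-dimensional. For $a\in\mathcal S$, with the Whittaker normalizations,*
$$\sum_i(-1)^i\operatorname{tr}\big(\theta\mid H_i(\Gamma_a,\pi)\big)=\sum_{\xi=\xi^\vee}2^{\nu-s(\xi)}\operatorname{tr}\big(\theta\mid\Pi_{\xi,\infty}^{P_a^+}\big).$$

*Proof.* Let $\overline G=PGL_{2n}$. The group $\Gamma_a$ embeds discretely in $\overline G_0$. By (10) for $GL_{2n}$ and $GL_1$,
$$\mathcal C:=C_c^\infty\big(\overline G(E)\backslash\overline G(\mathbb A)\big)^{KP_a^+}=C_c^\infty(\Gamma_a\backslash\overline G_0).$$
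By Shapiro's lemma, the dual of $H_i(\Gamma_a,\pi)$ is $\mathcal E^i=\operatorname{Ext}^i_{\overline G_0}(\mathcal C,\pi^\vee)$. Recall that $\pi^\vee\cong\pi$.

**Step 1: the completed block.** Let $\mathfrak z$ be the centre of the Bernstein block of $\pi$, and let $x\in\operatorname{Spec}\mathfrak z$ be the point of $\pi$. The block is the module category of an algebra finite over the Noetherian ring $\mathfrak z$ [Re, Chapter VI]. So Ext groups from a finitely generated module to $\pi$ can be computed after completion at $x$.

Since the $\tau_i$ are distinct, the completion of $\mathfrak z$ is
$$B=\mathbb C[[u_1,\dots,u_\nu]]\big/\Big(\sum n_iu_i\Big).$$
The formal family $\times_i\tau_i|\det|^{u_i}$ is projective, being a summand of the completion of Bernstein's projective generator. Its special fibre $\pi$ is the only simple object at $x$, and its endomorphism ring is $B$. So the completed block is Morita equivalent to $B$, and $\pi$ corresponds to $\mathbb C$.

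It follows that $\operatorname{Ext}^*(\pi,\pi)=\bigwedge^*\mathfrak t$, where $\mathfrak t$ is the tangent space at $x$. The involution $\theta$ sends $u_i$ to $-u_i$, so it acts on $\mathfrak t$ by $-1$.

For $\xi\in\Xi$, let $B_\xi$ be the quotient of $B$ obtained by equating the $u_i$ within each $I_j$. Its tangent space $\mathfrak t_\xi\subset\mathfrak t$ has codimension $\nu-s(\xi)$.

**Step 2: the completion of $\mathcal C$.** We claim that the block component of $\mathcal C$ is finitely generated, and that its completion corresponds to
$$\bigoplus_{\xi\in\Xi}B_\xi^{\,d_\xi},\qquad d_\xi=\dim\Pi_{\xi,\infty}^{P_a^+}.\tag{12}$$

We use the following facts on pseudo-Eisenstein series [MW, II.1, II.2, IV.1]. Let $y$ run over the cuspidal automorphic representations of standard Levi subgroups of $\overline G$. They form a disjoint union of varieties, each an orbit of unramified twists. Let $\mathcal I$ be the direct sum over these varieties of the algebraic sections of $y\mapsto\operatorname{Ind}(y)^{KP_a^+}$.

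* Pseudo-Eisenstein series give a surjection $\mathcal I\to\mathcal C$. Indeed, a function orthogonal to all of them has no nonzero cuspidal component along any parabolic, and so is zero.
* By the inner product formula, the kernel consists of the sections $\phi$ for which the rational section
$$\mathsf c(\phi)(y)=\sum_wM(w,w^{-1}y)\,\phi(w^{-1}y)$$
vanishes. Here $w$ runs over the permutations of the blocks of the Levi subgroup.
* The intertwining operators $M(w,y)$ are rational and are regular at unitary $y$. They satisfy $M(w'w,y)=M(w',wy)M(w,y)$.

Pass to the block of $\pi$. Only finitely many of the varieties remain, by [Ha]. Each is finite over $\operatorname{Spec}\mathfrak z$, because a global unramified twist is determined by its component at $0$. This proves finite generation.

The points $y$ above $x$ that contribute are the orderings of the collections $\xi\in\Xi$. They are unitary. The completion of $\mathcal I$ is the sum of its completions $\widehat{\mathcal I}_y$ at these points. By flatness, the completion of $\mathcal C$ is isomorphic to the image of $\mathsf c$ on $\bigoplus_y\widehat{\mathcal I}_y$.

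Different permutations give different orderings of $\xi$. So the entry of $\mathsf c$ between two orderings of the same $\xi$ is a single intertwining operator. These entries are isomorphisms, compatible with composition, and all other entries vanish. The image is therefore one copy of $\widehat{\mathcal I}_y$ for each $\xi$.

Finally, $B$ acts on $\widehat{\mathcal I}_y$ through $B_\xi$. This module is flat over $B_\xi$, with special fibre $\pi^{d_\xi}$. This proves (12).

**Step 3: reduction to degree zero.** By (12) and the Koszul resolution of $B_\xi$,
$$\mathcal E^*=\bigoplus_\xi\mathcal E_\xi^*,\qquad \mathcal E^*_\xi=\bigwedge\nolimits^*(\mathfrak t/\mathfrak t_\xi)\otimes\mathcal E_\xi^0,\qquad\dim\mathcal E^0_\xi=d_\xi,$$
as modules over $\bigwedge^*\mathfrak t$. In particular $\mathcal E^*$ is finite-dimensional.

By strong multiplicity one, the $\mathcal E_\xi^*$ are the generalized eigenspaces of the unramified Hecke operators. So $\theta$ maps $\mathcal E_\xi^*$ to $\mathcal E_{\xi^\vee}^*$, and only self-dual $\xi$ contribute to the trace. The action of $\theta$ is compatible with the module structure and is $-1$ on $\mathfrak t$. Hence, for self-dual $\xi$,
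$$\sum_i(-1)^i\operatorname{tr}(\theta\mid\mathcal E_\xi^i)=2^{\nu-s(\xi)}\operatorname{tr}(\theta\mid\mathcal E_\xi^0).$$

**Step 4: degree zero.** We have
$$\mathcal E^0=\operatorname{Hom}_{\overline G_0}\big(\pi,\ C^\infty(\overline G(E)\backslash\overline G(\mathbb A))^{KP_a^+}\big).$$
The Eisenstein series of $\Pi_\xi$ is regular at the unitary point. Take the additive character attached to $dt/t$, which is unramified outside $\{0,\infty\}$. By Shahidi's formula (see [Lo]), the Whittaker coefficient of this series is a finite product of local Jacquet integrals, divided by the partial $L$-value $\prod_{i<j}L^S(1,\Pi_i\times\Pi_j^\vee)$. This value is finite because the $\Pi_j$ are distinct and unitary. So the Whittaker coefficient is not identically zero.

Thus Eisenstein series realize $\Pi_\xi$ on a space of functions $\mathcal A_\xi$. Comparing dimensions with Step 3, these spaces account for all of $\mathcal E^0$.

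Let $\xi$ be self-dual. By the functional equation, $\mathcal A_\xi$ is stable under $\phi\mapsto\phi\circ\theta$. This operator preserves the nonzero global Whittaker functional. It is therefore the tensor product of the Whittaker-normalized local operators.

At $v\ne0,\infty$ the local operator fixes the spherical vector, since the Whittaker functional is nonzero on it. At $0$ it is the given operator on $\pi$. So $\mathcal E_\xi^0\cong\Pi_{\xi,\infty}^{P_a^+}$ compatibly with $\theta$. ∎

Insert Lemma 6.1 in Theorem 3.1, case (II), and use (4) with $e=0$ at $\infty$. This gives
$$\deg_\theta\pi=\sum_{\xi=\xi^\vee}2^{\nu-s(\xi)}\deg_\theta\Pi_{\xi,\infty}.\tag{13}$$

It remains to translate (13). Let $\rho\in A(\varphi)$. Every subrepresentation of $\rho$ restricts at $0$ to a sum of some of the $\varphi_i$, so it is nondegenerate. Thus $\rho$ is an orthogonal sum of distinct irreducible symplectic representations. If there are $s$ of them, then $|S_\rho|=2^s$. Likewise $|S_\varphi|=2^\nu$.

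Conversely, an irreducible self-dual representation of $\mathcal W$ that restricts at $0$ to a sum of distinct $\varphi_i$ is symplectic. Also, two symplectic representations are $Sp_{2n}$-conjugate as soon as they are isomorphic.

Lafforgue's correspondence is compatible with the local correspondence at every place [La, Théorème VI.9 and Corollaire VII.5], and depth zero corresponds to tame ramification. No Frobenius semisimplification is needed at $0$, because $\varphi$ is multiplicity free. So the correspondence identifies $\{\xi\in\Xi:\xi=\xi^\vee\}$ with $A(\varphi)$, and $\Pi_{\xi,\infty}=\pi_{\rho_\infty}$ with $\rho_\infty$ bounded.

Since $E_0\cong E_\infty$, Proposition 5.1 turns (13) into
$$\gamma(\varphi)=\sum_{\rho\in A(\varphi)}\frac{|S_\varphi|}{|S_\rho|}\,\gamma(\rho_\infty).$$
This proves Theorem B. ∎

## 7. Kazhdan's question

*Proof of Corollary C.* All terms of (2) are positive. So it suffices to find one symplectic $\rho$ with $\rho_0$ irreducible and $\rho_\infty$ discrete and reducible.

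Let $\chi$ be a character of $\mathbb F_{q^2}^\times$ of order $q+1$. Consider Katz's Kloosterman sheaf of rank $2n$ with multiplicative characters $\chi,\chi^{-1},1,\dots,1$ and an additive character coming from $k$. Pull it back by $t\mapsto t^{-1}$. By [Ka, §4.1 and Theorem 7.4.1], it has the following properties over $\bar k$.

* At $0$ it is totally wild with Swan conductor $1$, so inertia acts irreducibly.
* At $\infty$ it is tame, with one Jordan block for each of the characters $\chi,\chi^{-1},1$.
* It is self-dual, because the rank is even and the list of characters is stable under inversion.

Since $\chi^q=\chi^{-1}$, its isomorphism class is Frobenius-invariant. So it extends to a representation $\rho$ of $\mathcal W$. The dual of $\rho$ is a constant twist of $\rho$, so after a constant twist $\rho$ is self-dual.

The unipotent Jordan block at $\infty$ is nondegenerate for the invariant form, and it has even size $2n-2>0$. Hence the form is alternating. The parameter $\rho_\infty$ is the sum of two distinct irreducible symplectic representations of $W_{E_\infty}\times SL_2$, of dimensions $2n-2$ and $2$. Thus $|S_{\rho_\infty}|=4$, while $|S_\rho|=2$. Take $\varphi=\rho_0$. ∎

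**A numerical check** (not used above). Take $n=2$, $q$ odd, and $\varphi$ as in this proof. Then $\mathrm{Sym}^2\varphi$ has no inertia invariants and has conductor $12$, so $\gamma(\varphi)=q^6$. The extensions of $\varphi$ are Kloosterman sheaves [Ka, Theorem 8.7.1], determined by their four inertia characters at $\infty$.

The table lists the possible characters with $\rho_\infty$ discrete. Here $\eta$ is the quadratic character and $\varepsilon\in\{1,\eta\}$. The characters $\chi,\chi',\omega$ have order greater than $2$ and satisfy $\chi^{q+1}=\chi'^{\,q+1}=\omega^{q^2+1}=1$, with $\chi'\neq\chi^{\pm1}$.

| Characters | Number | $\gamma(\rho_\infty)/q^6$ | $[S_{\rho_\infty}:S_\rho]$ |
|---|---|---|---|
| $\varepsilon,\varepsilon,\varepsilon,\varepsilon$ | $2$ | $\frac{q^2+q+1}{(q+1)^2(q^2+1)}$ | $1$ |
| $1,1,\eta,\eta$ | $1$ | $\frac1{(q+1)^2}$ | $2$ |
| $\varepsilon,\varepsilon,\chi^{\pm1}$ | $q-1$ | $\frac2{(q+1)^2}$ | $2$ |
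| $\chi^{\pm1},\chi'^{\pm1}$ | $\frac{(q-1)(q-3)}8$ | $\frac4{(q+1)^2}$ | $2$ |
| $\chi^{\pm1},\chi^{\pm1}$ | $\frac{q-1}2$ | $\frac2{(q+1)^2}$ | $1$ |
| $\omega^{\pm1},\omega^{\pm q}$ | $\frac{q^2-1}4$ | $\frac2{q^2+1}$ | $1$ |

The products of the second and third columns add up to exactly $1$, in agreement with Theorem B. Formula (1) would count the three rows of index $2$ with half their weight.
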